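\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\res}{\mathop{\rm res}}
\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{Finite-gap approximation for all times for the self-focusing
Nonlinear Schr\"odinger equation and for closed vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth spatially periodic solution of the self-focusing
Nonlinear Schr\"odinger equation is a limit of finite-gap solutions of the same
period, uniformly on the whole $(x,t)$-plane and together with any number of
derivatives. No smallness or genericity is assumed, and the spectral curve may
have arbitrary singularities. The approximation theorems known so far hold on
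bounded time intervals. As a consequence, every smooth closed curve moving by
the Filament equation stays, for all times, as close as we wish to a closed
finite-gap filament.
\end{abstract}

How much of the dynamics of a soliton equation is seen by its finite-gap
solutions? For a smooth solution which is periodic in $x$, the question has a
weak and a strong form.

1) Can it be approximated by finite-gap solutions of the same period on a given
bounded time interval? Following \cite{G}, we call such approximations
{\bf periodic}.

2) Can this be done with an error which is small for all $x\in\R$ and all
$t\in\R$ at once? We call such approximations {\bf uniform}.

The first question reduces to the density of finite-gap Cauchy data. The second
does not. An arbitrarily small change of one frequency eventually separates two
solutions, and in the self-focusing case they may also separate exponentially.

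In this paper we construct {\bf uniform} approximations for all smooth periodic
solutions of the self-focusing Nonlinear Schr\"odinger equation (SfNLS)
\begin{equation}\label{nls}
iq_t+q_{xx}+2|q|^2q=0,\qquad q(x+1,t)=q(x,t),
\end{equation}
and of the Filament equation for closed curves in $\R^3$,
\begin{equation}\label{fil}
Y_t=Y_x\times Y_{xx},\qquad |Y_x|=1,\qquad Y(x+1,t)=Y(x,t).
\end{equation}
The precise statements are Theorems 1 and 2 at the end of the text. Smooth
always means $C^\infty$.

Periodic approximation goes back to the work of Marchenko and Ostrovskii
\cite{MO} on KdV. For (\ref{nls}) and (\ref{fil}) it was obtained by Grinevich
\cite{G}, by means of the isoperiodic deformations of \cite{GS95}. Density of
finite-gap Zakharov--Shabat potentials in various function spaces was proved by
Gr\'ebert and Kappeler \cite{GK} and by Djakov and Mityagin \cite{DM}. Kappeler
and Topalov \cite{KT} built Birkhoff coordinates for SfNLS near potentials with
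simple spectrum, and deduced approximation in $C([-T,T],H^k)$ for every finite
$T$ and every integer $k\ge0$. Klein and Kilian \cite{KK} proved that closed
finite-gap curves are $W^{2,2}$-dense. None of these theorems controls the error
on an infinite time interval. In fact, the introduction of \cite{G} dismisses
uniform approximation as impossible, on the heuristic ground that all frequencies
would have to be retained. We show that, for a given accuracy, finitely many
conditions suffice, and that the remaining open gaps always give enough freedom
to satisfy them.

Three difficulties have to be overcome.
\begin{enumerate}
\item Birkhoff coordinates need not exist near a given potential \cite{KT2}, and
solutions need not be almost periodic in time. So it is not clear in advance what
the frequencies are. We prove a Floquet theorem in the variable $t$, valid for
every solution, by the maximum principle on the spectral curve
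(Lemmas \ref{floq} and \ref{cont}).
\item The motion on a singular level set is very sensitive to the spectral curve.
We therefore keep a large finite part of the curve, and the corresponding
frequencies, exactly unchanged. These conditions must be shown to be independent
at \emph{every} smooth infinite-gap potential (Lemma \ref{onto}). For
nondegeneracy theorems at finite-gap potentials, which originate with Krichever,
see \cite{BK}.
\item Gronwall estimates for the Dubrovin equations grow with time. Instead we
compare the two solutions through the ratio of their wave functions, as in the
dressing method. This ratio is holomorphic in a large disc and close to the
identity on its boundary (Lemma \ref{comp}).
\end{enumerate}

We begin with the standard spectral theory \cite{ZS,FT}. For a solution $u$ of
(\ref{nls}) put
\[
Q=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\qquad
U=i\lambda\sigma_3+iQ,\qquad
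V=-2\lambda U+\begin{pmatrix}i|u|^2&-u_x\\ \bar u_x&-i|u|^2\end{pmatrix},
\]
where $\sigma_3={\rm diag}(1,-1)$. Let $F(x,t,\lambda)$ solve $F_x=UF$, $F_t=VF$,
$F(0,0,\lambda)=I$. For a scalar or matrix function put
$f^*(\lambda)=\overline{f(\bar\lambda)}^{\,\top}$, and call $f$ {\bf real} if
$f^*=f$. The matrix $F$ is entire in $\lambda$, $\det F=1$ and $F^*=F^{-1}$. Write
the {\bf monodromy matrix} as
\[
T(\lambda)=F(1,0,\lambda)=\Delta(\lambda)I+iK(\lambda),\qquad \tr K=0 .
\]
Then $\Delta$ and $K$ are real and $K^2=(1-\Delta^2)I$. The shifted potential
$u(x+\cdot,t)$ has the same $\Delta$, and its matrix $K$ is
$K(x,t,\lambda)=FK(\lambda)F^{-1}$. We omit $t$ when $t=0$, and identify solutions
with their Cauchy data. Variation of constants gives
\begin{equation}\label{var}
T^{-1}\delta T=i\int_0^1F^{-1}\delta Q\,F\,dx,\qquad
\delta\Delta=-\frac12\int_0^1\tr\big(K(x,\lambda)\,\delta Q\big)dx .
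\end{equation}
A prime denotes $\partial/\partial\lambda$. Contour integrals are taken
counterclockwise, and \emph{the sign $\oint$ includes the factor $1/2\pi i$}. We
use the operator norm for matrices.

Two well-known facts will be used. First, for integer $k\ge1$ the flow
(\ref{nls}) is global and continuous on $H^k$, and by the conservation laws the
solutions starting in a bounded set of $H^k$ remain in a bounded set for all
$t\in\R$ \cite{Bo,FT}. Second, uniformly on bounded sets of $H^3$,
\begin{equation}\label{as}
T=e^{i(\lambda+m/2\lambda)\sigma_3}+i\,\frac{\sin\lambda}{\lambda}\,Q(0)
+O\big(|\lambda|^{-2}e^{|\Im\lambda|}\big),\qquad m=\int_0^1|u|^2dx
\end{equation}
as $\lambda\to\infty$. This follows by diagonalizing $U$ up to $O(\lambda^{-2})$
with a periodic gauge transformation $I+Q\sigma_3/2\lambda+O(\lambda^{-2})$; see
\cite{FT}.

Fix a smooth potential $q$ and an integer $k\ge4$. Let $\cU$ be the unit ball of
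$H^k$ centered at $q$. Unless stated otherwise, all estimates are uniform in
$u\in\cU$ and in all shifts of $u$ in $x$ and $t$. A subscript $u$ or $q$ indicates
the potential. Put
\[
D_n=\{|\lambda-\pi n|\le1\},\qquad B_N=\{|\lambda|\le\pi(N+\tfrac12)\},\qquad
C_N=\partial B_N,
\]
\[
\cO(\rho)=\{|\lambda|\ge\pi N_0+\rho,\ \ |\lambda-\pi n|\ge\rho\
\mbox{ for all } n\in\mathbb Z\},
\]
where $N_0$ is a fixed large integer. By (\ref{as}) and Rouch\'e's theorem, the
functions $1-\Delta^2$, $\Delta'$, $K_{11}$ have no zeroes in $\cO(1/8)$. For
$N\ge N_0$ they have $4N+2$, $2N+1$, $2N+1$ zeroes in $B_N$ respectively. For
$|n|>N_0$ their zeroes in $D_n$ are, respectively,
\[
\tau_n\pm i\gamma_n,\qquad \alpha_n,\qquad \nu_n ,
\]
all at distance $O(1/n)$ from $\pi n$. Here $\tau_n,\alpha_n,\nu_n\in\R$ and
$\gamma_n\ge0$, because the three functions are real and $1-\Delta^2\ge0$ on $\R$.
The $n$-th gap is {\bf open} if $\gamma_n>0$ and {\bf closed} otherwise. At a
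closed gap $\alpha_n=\tau_n$ and $K(x,\alpha_n)=0$, since this matrix is Hermitian
and nilpotent. As in \cite{G}, a potential is {\bf finite-gap} if only finitely
many gaps are open.

On $\cO(1/4)$ define the {\bf quasimomentum} $p$ by $\cos p=\Delta$, $p-\lambda\to0$.
Put $s=\sin p$ and $S=K/s$. Then $S^2=I$, and by (\ref{as})
\begin{equation}\label{pS}
p=\lambda+\frac m{2\lambda}+O(\lambda^{-2}),\qquad
S(x,t,\lambda)=\sigma_3+\frac{Q(x,t)}\lambda+O(\lambda^{-2}).
\end{equation}
In particular $p'=-\Delta'/s=1+O(\lambda^{-2})$ on $\cO(1/2)$. Since $\cos\sqrt z$
is univalent for $|z|<\pi^2$, the function $(p-\pi n)^2$ extends holomorphically to
$D_n$, with zeroes $\tau_n\pm i\gamma_n$. Hence
\begin{equation}\label{loc}
p-\pi n=w_n\beta_n,\qquad w_n=\sqrt{(\lambda-\tau_n)^2+\gamma_n^2},
\end{equation}
where $\beta_n=1+O(1/n)$ is holomorphic in $D_n$. The root is cut along the
segment joining $\tau_n\pm i\gamma_n$, and $w_n=\lambda-\tau_n+O(\gamma_n^2)$ for
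$|\lambda-\pi n|\ge1/2$. Thus $(1-\Delta^2)/w_n^2$ is holomorphic in $D_n$, with
modulus bounded above and below. From $(1-\Delta^2)'(\alpha_n)=0$ we get
\begin{equation}\label{alpha}
\alpha_n-\tau_n=O(\gamma_n^2),\qquad 1-\Delta^2(\alpha_n)\asymp\gamma_n^2 .
\end{equation}
Also $|\Delta''(\alpha_n)|\asymp1$ by (\ref{as}).

To close gaps we use the numbers $z_n(u)=(-1)^nK_{12}(\nu_n)$, which depend
continuously on $u$. They are a variant of the perturbed Fourier coefficients of
\cite{KK}. Let $\hat u_n$ be the usual Fourier coefficients.

\begin{lemma}\label{four}
\begin{enumerate}
\item $|z_n-\hat u_n|\le C_0|n|^{-k-1}$ and $\gamma_n\le C|z_n|$. In particular
$\gamma_n=O(|n|^{-k})$, and $\gamma_n(q)$ decays faster than any power of $n$.
\item A finite-gap potential $u\in\cU$ is real analytic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r_1=\bar u$ and $r_{j+1}=i\partial_xr_j-u\sum_{l=1}^{j-1}r_lr_{j-l}$. Then
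$r_1,\dots,r_k$ and $r_{k+1}-(i\partial_x)^k\bar u$ are bounded in $H^1$. The sum
$r=\sum_{j=1}^kr_j(2\lambda)^{-j}$ satisfies
\[
i\bar u-2i\lambda r-iur^2-r_x=ir_{k+1}(2\lambda)^{-k}+O(\lambda^{-k-1}).
\]
For real $\lambda$ apply the periodic unitary gauge
$\Xi=(1+|r|^2)^{-1/2}\left(\begin{smallmatrix}1&-\bar r\\ r&1\end{smallmatrix}\right)$.
The anti-Hermitian matrix $\Xi^{-1}U\Xi-\Xi^{-1}\Xi_x$ has diagonal part
$i\lambda\sigma_3+O(1/\lambda)$ and lower left entry
$ir_{k+1}(2\lambda)^{-k}+O(\lambda^{-k-1})$, with errors in $L^2$. By Duhamel's
formula, $\tilde K=\Xi(0)^{-1}K\,\Xi(0)$ satisfies
\[
\tilde K_{12}=e^{i\lambda}(2\lambda)^{-k}\int_0^1\bar r_{k+1}e^{-2i\lambda x}dx
+O(\lambda^{-k-1}).
\]
At $\lambda=\nu_n=\pi n+O(1/n)$ this equals $(-1)^n\hat u_n+O(|n|^{-k-1})$. At the
same point $\|K\|=|z_n|$, so $\tilde K-K=O(|z_n|/|n|)$. This gives the first
estimate. The second follows from $|z_n|^2=1-\Delta^2(\nu_n)\asymp w_n^2(\nu_n)$.

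Let all gaps with $|n|>M$ be closed. Denote by $A_M$ the monic polynomial whose
roots are the zeroes of $\Delta'$ in $B_M$. Then $P=A_MK(x,\lambda)/\Delta'$ is
entire. By (\ref{pS}) it is a polynomial of degree $2M+1$, and the off-diagonal
part of its coefficient of $\lambda^{2M}$ is $-Q(x)$. So $P_x=[U,P]$ is an
autonomous polynomial system of ODE's for the coefficients of $P$, and its
solutions are analytic.
\end{proof}

We turn to the time evolution. On $\cO(1/4)$ put
\[
\Psi(x,t,\lambda)=\frac{I+S\sigma_3}{\sqrt{2+2S_{11}}}
=I+\frac{Q\sigma_3}{2\lambda}+O(\lambda^{-2}).
\]
Then $S\Psi=\Psi\sigma_3$, $\det\Psi=1$ and $\Psi^*=\Psi^{-1}$. The next lemma
defines the {\bf quasienergy} $\omega=\omega_u$. Its point is that the error does
not grow with $t$.

\begin{lemma}\label{floq}
There is a real holomorphic function $\omega=-2\lambda^2+O(1/\lambda)$ on
$\cO(1/2)$ such that
\begin{equation}\label{F}
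F(x,t,\lambda)=\Big(I+O\Big(\frac{\log|\lambda|}{|\lambda|}\Big)\Big)\,
e^{i(\lambda x+\omega t)\sigma_3}\,\Psi(0,0,\lambda)^{-1}
\end{equation}
uniformly in $x\in[0,1]$, $t\in\R$, $u\in\cU$. It depends continuously on $u$,
locally uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Since $F$ conjugates $S(0,0)$ to $S(x,t)$, we have
$F=\Psi(x,t)e^{i\chi(x,t)\sigma_3}\Psi(0,0)^{-1}$. Here $\chi$ is continuous,
$\chi(0,0)=0$, and $\chi$ is a real holomorphic function of $\lambda\in\cO(1/4)$.
The first column of $\Psi e^{i\chi\sigma_3}$ solves both linear equations, and
$\Psi_{21}/\Psi_{11}=\bar u/2\lambda+O(\lambda^{-2})$. So the logarithmic
derivatives of $\Psi_{11}e^{i\chi}$ in $x$ and $t$ are $i\lambda+O(1/\lambda)$ and
$-2i\lambda^2+O(1/\lambda)$. Writing $\chi(t)=\chi(0,t)$, we get for $x\in[0,1]$
\begin{equation}\label{chi}
\chi(x,t)=\chi(t)+\lambda x+O(1/\lambda),\qquad
\chi(t)=-2\lambda^2t+O\big((1+|t|)/|\lambda|\big).
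\end{equation}
We shall show that $\chi(t)$ is almost additive in $t$.

Let $\Gamma$ be the normalization of the {\bf spectral curve} $s^2=1-\Delta^2$,
and $\Gamma^+$ its part over $\Im\lambda>0$. Over $\cO(1/4)$ it has two sheets,
$s=\pm\sin p$. Let $b(\lambda)=\prod(\lambda-E)/(\lambda-\bar E)$, where $E$ runs
over the zeroes of $1-\Delta^2$ with $\Im E>0$, with multiplicities. In the upper
half of $\cO(1/4)$, Lemma \ref{four} gives
\[
0\le-\log|b|\le\sum\frac{2\Im E}{|\lambda-E|}
\le\frac2{|\lambda|}\sum(1+8|E|)\Im E=O(1/\lambda).
\]
Define on $\Gamma^+$
\[
v_{t_1,t_2}=\log\Big\|F(0,t_2)F(0,t_1)^{-1}\,\frac{sI+K(0,t_1)}{2s}\Big\|
+\frac12\log|b| .
\]
This function is subharmonic. Indeed, it is the sum of the logarithm of the norm
of a holomorphic matrix and of the harmonic function
$\frac12\log|b/(1-\Delta^2)|$. Over the real axis $\|K\|=|s|$, so $K/s$ has no
poles there. Moreover, there $(I+K/s)/2$ is an orthogonal projector, $F$ is unitary
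and $|b|=1$. Hence $v_{t_1,t_2}$ extends continuously by zero to the points over
$\R$. On the two sheets over $\cO(1/4)$,
\begin{equation}\label{v}
v_{t_1,t_2}=\mp\Im\big(\chi(t_2)-\chi(t_1)\big)+O(1/\lambda)
\end{equation}
\emph{uniformly in $t_1,t_2$}.

Fix $t_1,t_2$ and put $\eta=\chi(t_1)+\chi(t_2)-\chi(t_1+t_2)$. By (\ref{chi}),
$\eta\to0$ as $\lambda\to\infty$. The subharmonic function
$v_{0,t_1}+v_{t_1+t_2,t_2}=\mp\Im\eta+O(1/\lambda)$ vanishes over $\R$ and tends to
zero over $C_M$ as $M\to\infty$. Therefore it is nonpositive. Using both sheets and
the reality of $\eta$, we obtain $|\Im\eta|\le C/|\lambda|$ on $\cO(1/4)$, with $C$
independent of $t_1,t_2$.

Every $\lambda\in\cO(1/2)$ is the center of a disc of radius
$c(1+|\Im\lambda|)\le|\lambda|/2$ contained in $\cO(1/4)$. The gradient estimate
for harmonic functions gives $|\eta'|\le C|\lambda|^{-1}(1+|\Im\lambda|)^{-1}$.
Integrating along the vertical ray leading away from $\R$, we find
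\[
|\eta|\le\varepsilon(\lambda):=C|\lambda|^{-1}\log|\lambda|\qquad
\mbox{on }\cO(1/2).
\]
Now apply the argument of Hyers \cite{Hy}. Consecutive terms of the sequence
$2^{-j}\chi(2^jt)$ differ by at most $2^{-j-1}\varepsilon$. So it converges
uniformly in $t,\lambda,u$, and its limit differs from $\chi(t)$ by at most
$\varepsilon$. The limit is continuous and additive in $t$, hence has the form
$t\omega$. All the claims now follow from (\ref{chi}) and the continuity of the
flow.
\end{proof}

The {\bf branch points} are the zeroes of $1-\Delta^2$ of odd order. They form
non-real conjugate pairs. Join each pair $E,\bar E$ by a {\bf cut}. In $D_n$,
$|n|>N_0$, the cut is the vertical segment. The remaining cuts are disjoint simple
arcs in the disc $|\lambda|<\pi N_0+1/8$, each symmetric with respect to $\R$. We
identify the cut plane with the sheet $s=\sin p$ of $\Gamma$. A single-valued
holomorphic function in a cut domain is {\bf admissible} if near each cut it has
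the form
\begin{equation}\label{adm}
c+h(\lambda)\sqrt{(\lambda-E)(\lambda-\bar E)},
\end{equation}
where $c$ is a constant and $h$ is holomorphic in a full neighborhood of the cut.
For this it is enough that its differential extends holomorphically to $\Gamma$ and
is odd under the exchange of sheets. Indeed, the part of $\Gamma$ over a
neighborhood of the cut is an annulus. The differential has zero period there, and
the even part of its primitive is constant.

\begin{lemma}\label{cont}
The function $\omega$ extends to an admissible function in the cut plane.
\end{lemma}

\begin{proof}
Take any $M>N_0$. Let $H$ be the harmonic function on the part of $\Gamma$ over
$B_M$ with boundary values $\pm\Im\omega$ on the two circles over $C_M$. By
uniqueness, $H$ is odd under $(\lambda,s)\mapsto(\lambda,-s)$ and under
$(\lambda,s)\mapsto(\bar\lambda,\bar s)$. In particular it vanishes over $\R$.

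By (\ref{v}), $v_{0,t}=\mp t\Im\omega+O(1)$ over the upper half of $\cO(1/2)$. The
maximum principle gives $v_{0,t}+tH\le C$ over the upper half of $B_M$. Thus on the
first sheet over the upper half of $B_M\cap\cO(1/2)$ we have
$t(H-\Im\omega)\le C$ for all real $t$. Hence $H=\Im\omega$ there, and by symmetry
in the lower half too.

So $d\omega$ extends as the odd holomorphic differential $2i\partial H$, whose
periods are real. Since $\omega'$ is a real function, the period along a symmetric
loop around a cut is also purely imaginary. Therefore it is zero, and $\omega$ is
single-valued.
\end{proof}

Next we need linear functionals which measure the frequencies. They are given by
partially normalized differentials, in the spirit of \cite{MT,KT}. From now on,
spectral objects without a subscript belong to $q$.

\begin{lemma}\label{resid}
Let $g=g^\circ+\res g/(\lambda-\alpha_n)$, where $g^\circ$ is holomorphic in $D_n$.
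Then $\oint_{\partial D_n}p'g\,d\lambda=0$ if and only if
\[
\res g=\gamma_n^2\int_{-1}^1(g^\circ)'(\tau_n+i\gamma_n\xi)\,\rho_n(\xi)\,d\xi ,
\]
where $\rho_n=\pi^{-1}\sqrt{1-\xi^2}\,(1+O(1/n))$ does not depend on $g$.
\end{lemma}

\begin{proof}
We have $\oint p'd\lambda/(\lambda-\alpha_n)=1+O(n^{-2})$. Integrating by parts,
using (\ref{loc}) and shrinking the contour to the cut, we also have
\[
\oint p'g^\circ d\lambda=-\oint w_n\beta_n(g^\circ)'d\lambda
=-\frac{\gamma_n^2}\pi\int_{-1}^1\big(\beta_n(g^\circ)'\big)(\tau_n+i\gamma_n\xi)
\sqrt{1-\xi^2}\,d\xi .\qedhere
\]
\end{proof}

In Lemmas \ref{diff}--\ref{exist}, $N$ is a fixed sufficiently large integer, and
constants may depend on it.

\begin{lemma}\label{diff}
There are real functions $\varphi_d$, $1\le d\le2N+1$, such that:
\begin{enumerate}
\item $s\varphi_d$ is entire, $\oint_{\partial D_n}\varphi_d\,d\lambda=0$ for
$|n|>N$, and $\varphi_d=\lambda^{-d}+O(\lambda^{-d-1})$ on $\cO(1)$.
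\item If $\varphi$ is a nontrivial linear combination of the $\varphi_d$, then
$\omega'\varphi$ is meromorphic in $\mathbb C$, and
$0<|(\omega'\varphi)(\alpha_n)|\le C\gamma_n^2$ for all open gaps with $|n|$ large
enough.
\end{enumerate}
\end{lemma}

\begin{proof}
With $A_N$ as in the proof of Lemma \ref{four}, we look for $\varphi_d=p'g_d$, where
\[
g_d=a_d(\lambda)\Big(1+\sum_{|n|>N}\frac{c_n}{\lambda-\alpha_n}\Big),\qquad
a_d=\frac{\lambda^{2N+1-d}}{A_N(\lambda)},\qquad c\in\ell^1 .
\]
Then $s\varphi_d=-\Delta'g_d$ is entire. For $|n|>N$, each of the at most $4N+1$
linear factors of $a_d$ changes by a factor $1+O(1/n)$ in the disc
$|\lambda-\alpha_n|\le1/|n|$. So on the boundary of this disc
$|g_d|\le C|a_d(\alpha_n)|(1+|n|\,\|c\|_1)$, with $C$ independent of $N$. By
(\ref{alpha}) and Lemma \ref{four}, the $n$-th segment lies in the concentric disc
of half the radius. We estimate $(g_d^\circ)'$ on it by Cauchy's formula. Lemma
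\ref{resid} then turns the period conditions into a linear system $c=c^0+\mathcal Mc$
with
\[
|c^0_n|\le Cn^2\gamma_n^2,\qquad |(\mathcal Mc)_n|\le Cn^2\gamma_n^2\|c\|_1 ,
\]
again with $C$ independent of $N$. For large $N$ it has a unique solution in
$\ell^1$. By uniqueness the solution is real, and it decays faster than any power
of $n$. Hence $g_d=\lambda^{-d}+{\rm const}\cdot\lambda^{-d-1}+O(\lambda^{-d-2})$ on
$\cO(1)$. This proves the first claim.

Let $\varphi=p'g$ be a nontrivial combination. Then
$g=a\lambda^{-d}+a_1\lambda^{-d-1}+O(\lambda^{-d-2})$ for some $d\ge1$, $a\ne0$. By
Lemma \ref{cont}, $s\omega'$ is entire. So $\tilde g=\omega'/p'=-s\omega'/\Delta'$
has at most the simple pole $\alpha_n$ in $D_n$. Also
$\oint_{\partial D_n}p'\tilde g\,d\lambda=0$, and
$\tilde g=-4\lambda+O(1/\lambda)$ on $\cO(1)$. Cauchy's formula on $\partial D_n$
shows that on the $n$-th segment
\[
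(g^\circ)'=-da(\pi n)^{-d-1}(1+O(1/n)),\qquad (\tilde g^\circ)'=-4+O(1/n).
\]
By Lemma \ref{resid}, $|\res g|\asymp\gamma_n^2|n|^{-d-1}$ and
$|\res\tilde g|\asymp\gamma_n^2$ for large $|n|$. Since
$\omega'\varphi=(\Delta')^2g\tilde g/(1-\Delta^2)$, at an open gap (\ref{alpha})
yields
\[
|(\omega'\varphi)(\alpha_n)|=
\frac{\Delta''(\alpha_n)^2\,|\res g|\,|\res\tilde g|}{1-\Delta^2(\alpha_n)}
\asymp\gamma_n^2|n|^{-d-1}.\qedhere
\]
\end{proof}

Let $R$ be the real monic polynomial of degree $4N+2$ whose roots are the zeroes of
$1-\Delta_q^2$ in $B_N$. We say that $u\in\cU$ is {\bf $N$-matched} with $q$ if
$T_u-T_q$ is divisible by $R$ and
\[
\Theta_\varphi(u):=\oint_{C_N}(\omega_u-\omega_q)\,\varphi\,d\lambda=0
\qquad\mbox{for }\varphi=\varphi_1,\dots,\varphi_{2N+1}.
\]

\begin{lemma}\label{match}
If $u$ is $N$-matched with $q$, then $(\omega_u-\omega_q)/s_q$ is holomorphic in
$B_N$.
\end{lemma}

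\begin{proof}
The function $1-\Delta_u^2$ is divisible by $R$ and has $4N+2$ zeroes in $B_N$. So
it has the same zeroes there as $1-\Delta_q^2$, and we use the same cuts in $B_N$
for both potentials. Let $l$ be their number, and let $y$ be the square root of the
product of $\lambda-E$ over the $2l$ branch points in $B_N$.

Denote by $\mathcal A$ the space of admissible functions in $B_N$, and by
$\mathcal H$ that of holomorphic ones. Then $\omega_u-\omega_q\in\mathcal A$. The
functions with all constants in (\ref{adm}) equal to zero form the subspace
$y\mathcal H$. The function $s/y$ is holomorphic in $B_N$ and has $2N+1-l$ zeroes
there. Hence $\dim\mathcal A/s\mathcal H\le2N+1$. The $2N+1$ functionals
$f\mapsto\oint_{C_N}f\varphi_d\,d\lambda$ vanish on $s\mathcal H$. It suffices to
prove that they are linearly independent on $\mathcal A$, for then their common
kernel is $s\mathcal H$.

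Let a combination $\varphi$ annihilate $\mathcal A$. As $\mathcal A^*=\mathcal A$,
we may assume that $\varphi$ is real. Testing with $f=\lambda^jy$, $j\ge0$, we see
that the meromorphic function $y\varphi$ has no poles in $B_N$. Let $a$ be a small
loop around a cut in $B_N$. The function
\[
f(\lambda)=y(\lambda)\oint_a\frac{d\mu}{y(\mu)(\lambda-\mu)},\qquad
\lambda\mbox{ outside }a,
\]
continues to an admissible one, with constant $1$ at this cut and $0$ at the
others. Testing with it gives $\oint_a\varphi\,d\lambda=0$.

Together with Lemma \ref{diff}, this shows that $\varphi\,d\lambda$ is holomorphic
on all of $\Gamma$ and has zero periods around all cuts. (At a closed gap with
$|n|>N$ it has at most a simple pole, with zero residue.) Integrating over $C_M$,
$M\to\infty$, we see that $\varphi_1$ does not enter $\varphi$, so
$\varphi=O(\lambda^{-2})$. Thus $\varphi$ has a real admissible primitive $\Phi$ in
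the cut plane which tends to zero on $C_M$. Its constants in (\ref{adm}) are real.
So $\Im\Phi$ only changes sign across the cuts, and $|\Im\Phi|$ is continuous and
subharmonic in $\mathbb C$. By the maximum principle $\Im\Phi=0$, and $\varphi=0$.
\end{proof}

To produce matched potentials we linearize the matching conditions.

\begin{lemma}\label{lin}
Let $\varphi$ be a linear combination of the $\varphi_d$. The functional
$\Theta_\varphi$ is continuous on $\cU$ and Fr\'echet differentiable at $q$, with
\[
\delta\Theta_\varphi=\sum\kappa_n\,\delta\Delta(\alpha_n)
+\oint_{C_N}\omega'\varphi\,\frac{\delta\Delta}{\Delta'}\,d\lambda
+c_\varphi\,\delta m,\qquad
\kappa_n=\frac{(\omega'\varphi)(\alpha_n)}{\Delta''(\alpha_n)} .
\]
The sum is over the open gaps with $|n|>N$, and the constant $c_\varphi$ is linear
in $\varphi$.
\end{lemma}

\begin{proof}
Continuity follows from Lemma \ref{floq}. Since
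$(\omega_u-\omega_q)\varphi=O(\lambda^{-2})$, we have
$\Theta_\varphi=-\sum_{|n|>N}I_n$, where $I_n$ is the same integral over
$\partial D_n$. By Lemma \ref{cont} and (\ref{loc}),
$\omega_u=c_u+(p_u-\pi n)e_u$ in $D_n$, with $c_u$ constant and $e_u$ holomorphic.
We find $c_u$ by dividing by $p_u-\pi n$ and integrating over $\partial D_n$. This
shows that $e_u=O(n^2)$ and that $e_u$ is continuous in $u$. As $\varphi$ has zero
period and $(p_q-\pi n)\varphi$ is holomorphic in $D_n$,
\[
I_n(u)=\oint_{\partial D_n}(p_u-p_q)\,e_u\,\varphi\,d\lambda .
\]
So $I_n$ is differentiable at $q$, and $\delta I_n=\oint\delta p\;e_q\varphi\,d\lambda$.

To differentiate the series we need a summable Lipschitz bound. Split
$p_u=p_u^++p_u^-$ into the regular and principal parts of its Laurent series in the
annulus $1/2\le|\lambda-\pi n|\le3/2$. In this annulus $|\sin p_u|$ is bounded
below, and the first two $u$-derivatives of $\Delta_u$ are bounded uniformly in
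$n$. Hence so are those of $p_u^\pm$ on $\partial D_n$. By (\ref{loc}),
$p_u^-=O(\gamma_n(u)^2)=O(n^{-2k})$ throughout $\cU$. Taylor's formula with step
$|n|^{-k}$ then shows that the first $u$-derivative of $p_u^-$ is $O(|n|^{-k})$ for
$\|u-q\|_{H^k}\le1/2$. To treat $p^+$, note that for $h$ holomorphic in $D_n$
\[
\oint_{\partial D_n}h\varphi\,d\lambda=
\oint_{\partial D_n}\frac{h(\lambda)-h(\tau_n)}{\lambda-\tau_n}\,
(\lambda-\tau_n-w_n)\,\varphi\,d\lambda=O\big(\gamma_n^2|n|^{-1}\max|h|\big).
\]
Thus $|I_n(u)|\le C|n|^{1-k}\|u-q\|_{H^k}$, and termwise differentiation is
justified by dominated convergence.

Put $r=\delta\Delta/\Delta'=\delta p/p'$. Since $p'e_q=\omega'-(p-\pi n)e_q'$,
\[
\delta I_n=\oint_{\partial D_n}r\omega'\varphi\,d\lambda
-\frac{\delta\Delta(\alpha_n)}{\Delta''(\alpha_n)}\,
\big[(p-\pi n)e_q'\varphi\big](\alpha_n).
\]
At a closed gap $\delta\Delta(\alpha_n)=0$ by (\ref{var}). At an open gap
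$p'\varphi=-\Delta's\varphi/(1-\Delta^2)$ vanishes at $\alpha_n$, so the bracket
equals $(\omega'\varphi)(\alpha_n)$. The integrals of $r\omega'\varphi$ over
$\partial D_n$, $N<|n|\le M$, add up to the integral over $C_M$ minus that over
$C_N$. On $C_M$ we have $\omega'\varphi={\rm const}+O(1/\lambda)$, and
$r=\delta m/2\lambda+O(\lambda^{-2})$ by (\ref{var}) and (\ref{pS}). Letting
$M\to\infty$ gives the formula.
\end{proof}

Let $J(u)$ be the remainder of the traceless part of $T_q^{-1}T_u$ after division
by $R$. It lies in the real vector space of traceless matrix polynomials of degree
less than $4N+2$ with $J^*=-J$. If $J(u)=0$, then $T_q^{-1}T_u\equiv fI$ and
$f^2\equiv1$ modulo $R$. For $u$ near $q$ the function $f+1$ is invertible modulo
$R$, so $f\equiv1$. Therefore the zeroes near $q$ of the map
\[
\cG=(J,\Theta_{\varphi_1},\dots,\Theta_{\varphi_{2N+1}})
\]
are $N$-matched with $q$. This map takes values in a finite-dimensional real vector
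space $\mathcal E$, and $\cG(q)=0$.

\begin{lemma}\label{onto}
If $q$ is not finite-gap, the differential of $\cG$ at $q$ is surjective.
\end{lemma}

\begin{proof}
Otherwise there are a combination $\varphi$ and a traceless matrix polynomial $L$
of degree less than $4N+2$, not both zero, such that
\[
\oint_{C_N}\tr(L\,\delta J)\frac{d\lambda}R+\delta\Theta_\varphi=0
\qquad\mbox{for all }\delta q .
\]
By (\ref{var}) and Lemma \ref{lin} this means $\int_0^1\tr(W\delta Q)\,dx=0$, where
\[
W(x)=c_\varphi Q-\frac12\sum\kappa_nK(x,\alpha_n)
+\oint_{C_N}(F\Lambda F^{-1})(x,\mu)\,d\mu,\qquad
\Lambda=\frac{iL}R-\frac{\omega'\varphi\,K}{2\Delta'} .
\]
Hence $W(x)$ is diagonal for $x\in[0,1]$. Consider the traceless matrix
\[
Z(x,\lambda)=-c_\varphi\sigma_3
-\frac12\sum\frac{\kappa_nK(x,\alpha_n)}{\lambda-\alpha_n}
+\oint_{C_N}\frac{(F\Lambda F^{-1})(x,\mu)}{\lambda-\mu}\,d\mu .
\]
The last term is defined for $\lambda$ outside $B_N$. Since $\Lambda$ is
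meromorphic, this term continues to a rational function of $\lambda$. The
$\kappa_n$ decay faster than any power of $n$, by Lemmas \ref{four} and \ref{diff}.
Using $U(\lambda)-U(\mu)=i(\lambda-\mu)\sigma_3$, we obtain
\begin{equation}\label{Z}
Z_x-[U,Z]=-i[\sigma_3,W]=0,\qquad 0\le x\le1 .
\end{equation}

We claim that $Z(1,\lambda)=Z(0,\lambda)$. As $\lambda\to i\infty$, $Z$ has an
asymptotic expansion $\sum_{j\ge0}Z_j(x)\lambda^{-j}$ with smooth coefficients,
which may be differentiated in $x$. By (\ref{Z}),
\[
\partial_xZ_j=i[\sigma_3,Z_{j+1}]+i[Q,Z_j],
\]
and $\tr Z^2$ does not depend on $x$. The first nonzero coefficient, if there is
one, is therefore a constant multiple of $\sigma_3$. For each later coefficient,
the recursion expresses the off-diagonal part through the previous coefficients.
The constancy of $\tr Z^2$ does the same for the diagonal part. By induction, each
$Z_j$ is a polynomial with constant coefficients in $q,\bar q$ and their
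derivatives. So $Z_j(1)=Z_j(0)$. On the other hand, $Z(1,\lambda)-Z(0,\lambda)$ is
rational, because $K(x,\alpha_n)$ is periodic. Its expansion vanishes, and the
claim follows.

By (\ref{Z}), $Z(0,\lambda)$ now commutes with $T(\lambda)$. Hence
$Z(0,\lambda)=\zeta(\lambda)K(\lambda)$ with a meromorphic scalar $\zeta$. Outside
$B_N$ the matrix $K$ vanishes only at the closed gaps, and there to first order. So
outside $B_N$ the function $\zeta$ has at most simple poles, at the points
$\alpha_n$. Thus $\zeta\Delta'$ has finitely many poles. It is uniformly bounded on
the circles $C_M$, since $(\zeta\Delta')^2=\frac12(p')^2\tr Z^2$. Therefore
$\zeta\Delta'$ is \emph{rational}.

At every open gap with $|n|>N$, comparison of residues gives
\[
(\zeta\Delta')(\alpha_n)=-\tfrac12(\omega'\varphi)(\alpha_n).
\]
There are infinitely many such gaps, and the right-hand side decays faster than any
power of $n$. A rational function with this property is zero. So
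$(\omega'\varphi)(\alpha_n)=0$ at all these gaps, and $\varphi=0$ by Lemma
\ref{diff}. Then $0=Z(0,\lambda)=iL/R$, so $L=0$ as well. This is a contradiction.
\end{proof}

\begin{lemma}\label{exist}
There is a finite-gap potential $u\in\cU$ which is $N$-matched with $q$.
\end{lemma}

\begin{proof}
If $q$ is finite-gap, take $u=q$. Otherwise, by Lemma \ref{onto}, the differential
of $\cG$ has a linear right inverse $\iota$, which we may take with values in
trigonometric polynomials. Fix a small $\rho>0$ such that
$|\cG(q+\iota a)-a|\le\rho/2$ for all $a\in\mathcal E$ with $|a|\le\rho$. Put
\[
\mathcal K_M=\{v:\ \hat v_n=0\mbox{ for }|n|\le M,\quad
|\hat v_n+\hat q_n|\le C_0|n|^{-k-1}\mbox{ for }|n|>M\}.
\]
These sets are convex and compact in $H^k$, and they shrink to $0$ as $M\to\infty$.
Choose $M>N$ larger than the degrees of the polynomials $\iota a$. Since $\cG$ is
continuous and the ball $|a|\le\rho$ is compact, for large $M$ we also have
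$|\cG(u)-a|\le\rho$ whenever $u=q+\iota a+v$, $|a|\le\rho$, $v\in\mathcal K_M$.

For such $u$ we have $\hat u_n=\hat q_n+\hat v_n$ when $|n|>M$. So by Lemma
\ref{four} the map
\[
(a,v)\longmapsto\Big(a-\cG(u),\ \ v-\sum_{|n|>M}z_n(u)e^{2\pi inx}\Big)
\]
sends $\{|a|\le\rho\}\times\mathcal K_M$ into itself. It is continuous, because
convergence in $\mathcal K_M$ is convergence of each Fourier coefficient. By
Schauder's theorem it has a fixed point. There $\cG(u)=0$ and $z_n(u)=0$ for
$|n|>M$, so all these gaps are closed.
\end{proof}

It remains to show that matched solutions never separate. Let $u$ be $N$-matched
with $q$. With $S_u$ and $S_q$ taken at $x=t=0$, put
\begin{equation}\label{X}
G=\tfrac12(I+S_uS_q),\qquad
X(x,t,\lambda)=F_u\,G\,e^{it(\omega_q-\omega_u)S_q}\,F_q^{-1}.
\end{equation}

\begin{lemma}\label{comp}
The matrix $X$ is holomorphic in $B_N$, and $\|X-I\|\le CN^{-1}\log N$ for all
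$\lambda\in B_N$, $x\in[0,1]$, $t\in\R$. The constant $C$ depends only on $q$ and
$k$.
\end{lemma}

\begin{proof}
In $B_N$ the product $s_us_q$ equals $R$ times a holomorphic function without
zeroes. The matrix $K_uK_q=(1-\Delta_q^2)I+(K_u-K_q)K_q$ is divisible by $R$. So $G$
is holomorphic. The exponential in (\ref{X}) is holomorphic by Lemma \ref{match}.

Since $S_uG=GS_q$, the matrix $\Psi_u(0,0)^{-1}G\,\Psi_q(0,0)$ is diagonal on $C_N$.
It equals $I+O(1/N)$ there. Substitute (\ref{F}) for $F_u$ and $F_q$ in (\ref{X}).
The three exponentials commute with this diagonal matrix and cancel. Hence
$X=I+O(N^{-1}\log N)$ on $C_N$, and the maximum principle completes the proof.
\end{proof}

At $\lambda=0$ the matrix $X$ satisfies $X_x=iQ_uX-iXQ_q$. Integrating in $x$ and
applying Lemma \ref{comp}, we get
\[
\Big|\int_0^x(u-q)(\xi,t)\,d\xi\Big|\le CN^{-1}\log N,\qquad x\in[0,1],\ t\in\R .
\]
The difference $u-q$ is bounded in $H^k$ uniformly in $t$ and $N$. Integration by
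parts gives $\|u-q\|_{L^2}^2\le CN^{-1}\log N$ for all $t$. By interpolation,
$u-q\to0$ in $H^{k-1}\subset C^{k-2}$ as $N\to\infty$, uniformly in $t\in\R$. Take
for $u$ the potentials of Lemma \ref{exist}, which are smooth by Lemma \ref{four}.
Their non-real zeroes of $1-\Delta^2$ outside $B_N$ are simple, as are those of $q$.
Since $k$ was arbitrary, we have proved:

\begin{theorem}
Let $q(x,t)$ be any smooth solution of SfNLS with period $1$ in $x$. For every
$\epsilon>0$ and every integer $\ell\ge0$ there is a finite-gap solution $q^F(x,t)$
with the same period such that
\[
\left|\frac{\partial^j}{\partial x^j}\big(q^F(x,t)-q(x,t)\big)\right|<\epsilon
\qquad\mbox{for all }x\in\R,\ t\in\R,\ 0\le j\le\ell .
\]
Moreover, $q^F$ can be chosen so that the functions $1-\Delta^2$ of $q^F$ and of $q$
have the same zeroes in any prescribed disc, and the same non-real multiple zeroes
in the whole plane, counting multiplicities.
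\end{theorem}

If $q$ has no non-real multiple zeroes, then neither has $q^F$, and $q^F$ is an
ordinary quasiperiodic theta-functional solution \cite{IK}. In general, singular
finite-gap curves must be allowed, as they are in \cite{G}. For example, the
breather of \cite{AK} is not almost periodic in $t$, so it is not a uniform limit
of quasiperiodic solutions. Infinite smoothness is essential for our proof of Lemma
\ref{onto}. We make no claim about data of finite smoothness, or about the number
of gaps needed for a given $\epsilon$.

We finish with the Filament equation. Here one more point arises: a filament drifts
through space, and its drift has to be reproduced with a small error for all times.
We use the correspondence of Hasimoto \cite{Ha} and the formula of Sym \cite{Sy}.
Identify $\R^3$ with $su(2)$, with $|a|^2=\det a$ and $a\times b=\frac12[a,b]$. For
a solution $u$ of (\ref{nls}) and $\lambda_0\in\R$, put
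$\Sigma_u=F_u^{-1}F_u'|_{\lambda=\lambda_0}$. Then
\[
\Sigma_x=F^{-1}i\sigma_3F,\qquad
\Sigma_t=\Sigma_x\times\Sigma_{xx}-4\lambda_0\Sigma_x .
\]
So $Y_u(x,t)=\Sigma_u(x+4\lambda_0t,t)$ is a unit speed solution of the Filament
equation. It is called {\bf finite-gap} if $u$ is. Since $F(x+1,t)=F(x,t)T$, the
curve and its frame are periodic exactly when
\begin{equation}\label{closed}
T(\lambda_0)=\pm I,\qquad T'(\lambda_0)=0 .
\end{equation}
These are the closure conditions of \cite{GS97}.

Up to a rigid motion, every smooth solution $Y$ of (\ref{fil}) arises in this way.
Indeed, choose along $Y(\cdot,0)$ a periodic normal frame with constant twist, and
lift it to $g(x)\in SU(2)$ with $Y_x=g^{-1}i\sigma_3g$. Then
$g_xg^{-1}=i\lambda_0\sigma_3+iQ$ with a constant $\lambda_0$ and a smooth periodic
potential $q$. After a rigid motion $g(0)=I$ and $Y(0,0)=0$. So $Y=Y_q$ at $t=0$,
and hence for all $t$ by uniqueness of smooth solutions.

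\begin{theorem}
Let $Y(x,t)$ be any smooth closed solution of the Filament equation (\ref{fil}). For
every $\epsilon>0$ and every integer $\ell\ge0$ there is a closed finite-gap
solution $Y^F(x,t)$ of the same length such that
\[
\left|\frac{\partial^j}{\partial x^j}\big(Y^F(x,t)-Y(x,t)\big)\right|<\epsilon
\qquad\mbox{for all }x\in\R,\ t\in\R,\ 0\le j\le\ell .
\]
\end{theorem}

\begin{proof}
Let $Y=Y_q$. Take $N$ large and $u$ from Lemma \ref{exist}. By (\ref{closed}), $K_q$
has a zero of some order $d\ge2$ at $\lambda_0$. As $K_q$ is Hermitian on $\R$, the
polynomial $R$ has a zero of order $2d$ there. Hence
$T_u-T_q=O((\lambda-\lambda_0)^{2d})$. So $u$ satisfies (\ref{closed}), and
$Y^F=Y_u$ is closed.

The same estimate shows that $S_uS_q=\pm I$ at $\lambda_0$. Since
$G=X(0,0,\cdot)$ is close to $I$, we conclude that $G(\lambda_0)=I$. By Lemma
\ref{match}, $(\omega_q-\omega_u)S_q$ is a holomorphic multiple of $K_q$. Therefore,
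for every $t$, the exponential in (\ref{X}) is $I+O((\lambda-\lambda_0)^2)$ and does
not contribute to Sym's formula. Thus, at $\lambda=\lambda_0$,
\[
\Sigma_u-\Sigma_q=F_q^{-1}X^{-1}X'F_q-G' .
\]
The matrix $F_q(x,t,\lambda_0)$ is unitary. By Lemma \ref{comp} and Cauchy's
estimate, the right-hand side is $O(N^{-2}\log N)$ for $x\in[0,1]$, $t\in\R$. The
left-hand side is periodic in $x$, so the bound holds for all $x$. The
$x$-derivatives of $\Sigma_u$ and $\Sigma_q$ of orders $1,\dots,k+1$ are bounded
uniformly in $x$, $t$ and $N$. Taking $k\ge\ell$ and interpolating, we obtain the
theorem.
\end{proof}

\end{document}
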